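\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\h}{\operatorname{ht}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hm}{h_{\max}}
\newcommand{\A}{\mathsf A}

\begin{document}
\title{Entropy and Escape of Mass for Arithmetic Quotients of Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much entropy can escape to infinity, for every diagonal flow on an irreducible non-compact arithmetic quotient of a semisimple group. The resulting inequality between entropy and mass in the cusp has the optimal constant and a power-saving error term. For the singular flow on the space of three-dimensional lattices we find the exact order of the error term.
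\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be the translation by a diagonalizable element on a non-compact space $X=\Gamma\backslash G$ of finite volume. A sequence of $T$-invariant probability measures may lose mass in a weak$^*$ limit. How much can it lose if the entropies are large? For the modular surface this was answered by Einsiedler, Lindenstrauss, Michel, and Venkatesh \cite{ELMV}. Our starting point is the following theorem in higher rank. In it, the height $\h(x)$ of a lattice $x$ is the largest inverse covolume of a rational line or plane, and $X_{\ge M}=\{x:\h(x)\ge M\}$.

\begin{thm}[Einsiedler--Kadyrov \cite{EK}]\label{thm:EK}
Let $X=\SL_3(\Z)\backslash\SL_3(\R)$ and $T(x)=x\diag(e^{1/2},e^{1/2},e^{-1})$. For large $M$, every $T$-invariant probability measure $\mu$ satisfies
\[
h_\mu(T)\le 3-\mu(X_{\ge M})+\varphi(M),\qquad \varphi(M)=O\Big(\frac{\log\log M}{\log M}\Big).
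\]
\end{thm}

Several extensions are known. In real rank one, escaping mass can carry exactly half of the maximal entropy \cite{EKP,KP}. Hilbert modular spaces were treated in \cite{Kad}. Kadyrov, Kleinbock, Lindenstrauss, and Margulis \cite{KKLM} handled the flows on $\SL_d(\Z)\backslash\SL_d(\R)$ with two distinct eigenvalues; see \cite{Kim} for sharpness. Mor \cite{Mor1,Mor2} obtained an upper bound for every diagonal flow on that space and announced that it is sharp. Solan \cite{Sol} has related results on dimension. For general $\Gamma\backslash G$, Guan and Shi \cite{GS} proved a dimension gap for orbits that diverge on average, with a non-optimal constant. In this paper we give the sharp answer for all irreducible arithmetic quotients and all diagonal flows.

Let $\mathbf G$ be a connected, simply connected, almost $\Q$-simple group of $\Q$-rank $r\ge1$. Let $G=\mathbf G(\R)$, let $\Gamma\subset\mathbf G(\Q)$ be an arithmetic subgroup, and let $X=\Gamma\backslash G$. By Margulis' arithmeticity theorem this covers, up to finite covers and compact factors, every irreducible non-uniform lattice in higher rank. Fix a maximal compact subgroup $K$, the associated Euclidean norm on the Lie algebra $\mathfrak g$, and a $\Gamma$-stable lattice $\mathfrak g_\Z\subset\mathfrak g_\Q$.

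\begin{mydef}\label{def:ht}
For a maximal proper $\Q$-parabolic subgroup $P$ with nilradical $\mathfrak n_P$, let $d_P(g)$ be the covolume of $\operatorname{Ad}(g^{-1})(\mathfrak n_P\cap\mathfrak g_\Z)$ in its span. The {\rm height} of $x=\Gamma g$ is $\h(x)=\max_P d_P(g)^{-1}$.
\end{mydef}

For $\SL_3$ this is comparable to the cube of the height in Theorem~\ref{thm:EK}.

Let $\mathfrak s\subset\mathfrak a$ be the Lie algebras of a maximal $\Q$-split torus and a maximal $\R$-split torus. We may assume that $\mathfrak a$ is orthogonal to the Lie algebra of $K$. Order the rational and real roots compatibly. Let $W$ be the real Weyl group, and let $\rho$ be half the sum of the positive real roots, with multiplicities. Let $P_1,\dots,P_r$ be the standard maximal $\Q$-parabolic subgroups, and put $\chi_i(Y)=\operatorname{tr}(\operatorname{ad}Y|\mathfrak n_{P_i})$. Finally, let $H\in\mathfrak a$ be dominant and nonzero, and put $a=\exp H$ and $T(x)=xa$. The Haar measure has entropy $\hm=2\rho(H)$. We define
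\begin{equation}\label{eq:hinf}
h_\infty=\max_{1\le i\le r}\max\big\{\rho(H-Y): Y\in\conv(WH),\ \chi_i(Y)=0\big\},\qquad \kappa=\hm-h_\infty .
\end{equation}
Here $\kappa>0$, since $\rho(H-Y)$ reaches $\hm$ only at the antidominant vertex of $\conv(WH)$, where every $\chi_i$ is negative. Our main result is the following.

\begin{thm}\label{thm:main}
There exist $c>0$ and $M_0$ such that for every $T$-invariant probability measure $\mu$ on $X$ and every $M\ge M_0$,
\[
h_\mu(T)\le \hm-\kappa\,\mu(X_{\ge M})+M^{-c}.
\]
\end{thm}

The constant $\kappa$ cannot be increased. In fact $h_\infty$ describes exactly how entropy fails to be upper semicontinuous. For an invariant measure with $\mu(X)\le1$ we write $h(\mu)=\mu(X)h_{\mu/\mu(X)}(T)$, with $h(0)=0$.

\begin{thm}\label{thm:limit}
If $T$-invariant probability measures $\mu_j$ converge to $\mu$ in the weak$^*$ topology, then
\[
\limsup_{j\to\infty}h_{\mu_j}(T)\le h(\mu)+(1-\mu(X))\,h_\infty .
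\]
For every $T$-invariant $\mu$ with $\mu(X)\le1$, equality holds for some sequence converging to $\mu$.
\end{thm}

Since $h(\mu)\le\mu(X)\hm$, with equality for multiples of the Haar measure, we obtain:

\begin{cor}
Let $h\in[h_\infty,\hm]$. If $\liminf h_{\mu_j}(T)\ge h$, then every weak$^*$ limit $\mu$ satisfies $\mu(X)\ge(h-h_\infty)/\kappa$. This bound is attained.
\end{cor}

For $\Gamma=\SL_d(\Z)$, formula \eqref{eq:hinf} gives Mor's constant $\kappa=\sum_j\max(H_j,0)$. For $\Gamma=\Sp_{2d}(\Z)$ and $H$ with eigenvalues $\pm H_1,\dots,\pm H_d$ it gives $\kappa=\sum_j|H_j|$; see Remark~\ref{rem:examples}.

The Haar measure of $X_{\ge M}$ is at least a power of $1/M$, so the error term in Theorem~\ref{thm:main} is optimal apart from the value of $c$. We do not determine the best $c$ in general. We do determine it in the setting of \cite{EK}.

\begin{thm}\label{thm:SL3}
With the space, map, and height of Theorem~\ref{thm:EK}, the smallest admissible error term satisfies $\varphi(M)\asymp 1/M$ for large $M$. The lower bound comes from measures supported in $X_{\ge M}$.
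\end{thm}

The upper bounds use height functions in the manner of \cite{EMM,EM}, as in \cite{KKLM}. Choosing their exponents corresponds to optimizing Mor's linear functionals. The main additions are a choice of exponents that loses nothing, for every root system (\S\ref{sec:poly}), and a renewal argument that gives the power saving (\S\ref{sec:mainprop}). The lower bound uses orbits that rise and fall in the cusp of one parabolic subgroup. For $\SL_d$ this picture is described in \cite{Mor2}, and parabolic subgroups play a similar role in negative curvature \cite{RV}.

Background is collected in \S\ref{sec:prelim}. Theorem~\ref{thm:main} and the inequality in Theorem~\ref{thm:limit} are proved in \S\ref{sec:proof}, sharpness in \S\ref{sec:sharp}, and Theorem~\ref{thm:SL3} in \S\ref{sec:SL3}.

\section{Preliminaries}\label{sec:prelim}

Implied constants may depend on $X$ and $a$. We use a left-invariant Riemannian metric on $G$ and the induced metric on $X$. Haar measures are denoted by $\vol$.

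\subsection{Roots and reduction theory}\label{sec:roots}
We identify $\mathfrak s^*$ with the functionals on $\mathfrak a$ that vanish on $\mathfrak s^\perp$. The following facts are standard \cite{BT}. The $\Q$-roots form an irreducible root system in $\mathfrak s^*$. We denote its simple roots by $\alpha_i$, the basis dual to the $\alpha_i^\vee$ by $\omega_i$, its dominant cone by $\mathcal C$, and its Weyl group by $W_0$. We have $\chi_i=c_i\omega_i$ with $c_i>0$.

Let $\rho_0\in\mathfrak s^*$ be half the sum of the positive $\Q$-roots, with multiplicities. Then $\rho-\rho_0$ is half the sum of the positive real roots that vanish on $\mathfrak s$. Every element of $W_0$ is the restriction of an element of $W$. After correcting by the Weyl group of the centralizer of $\mathfrak s$, that element fixes $\rho-\rho_0$.

Write the Iwasawa decomposition as $g\in N\exp(\A(g))K$ with $\A(g)\in\mathfrak a$. A group $P=qP_iq^{-1}$ with $q\in\mathbf G(\Q)$ has \emph{type $i$}, and we put $\ell_P=-c_i^{-1}\log d_P$. Then $\ell_P(g)-\omega_i(\A(q^{-1}g))$ is constant. The functions $\ell_P$ and $\log\h$ are uniformly Lipschitz. For a minimal $\Q$-parabolic subgroup $Q$, let $Q_i\supset Q$ be the maximal one of type $i$.

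\begin{lem}\label{lem:red}
For every $g\in G$ there are a minimal $\Q$-parabolic subgroup $Q$ and $p\in\mathfrak s$ such that, for all $i$, we have $\alpha_i(p)\ge-O(1)$ and
\[
\ell_{Q_i}(g)=\omega_i(p)+O(1),\qquad \ell_P(g)\le\omega_i(p)-\alpha_i(p)+O(1)\quad\text{for $P\ne Q_i$ of type $i$}.
\]
Moreover $\h$ is proper, $\h\gg1$, and the injectivity radius at $x$ is $\gg\h(x)^{-O(1)}$.
\end{lem}

\begin{proof}
Let $P_0=\bigcap_i P_i$. By reduction theory \cite[\S\S13, 15]{Bor} we can write $g=qb\exp(p)k$. Here $q\in\Gamma\Xi$ for a fixed finite $\Xi\subset\mathbf G(\Q)$, the element $b$ lies in a fixed compact subset of $P_0$, $k\in K$, and $\alpha_i(p)\ge-O(1)$. Put $Q=qP_0q^{-1}$.

Let $v_P$ be the wedge of a basis of $\mathfrak n_P\cap\mathfrak g_\Z$, so that $d_P(g)=\|g^{-1}v_P\|$. The vector $q^{-1}v_{Q_i}$ is one of finitely many multiples of $v_{P_i}$. This gives the first estimate.

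For any $P$ of type $i$, the Bruhat decomposition over $\Q$ shows that $q^{-1}v_P$ is a multiple of $uwv_{P_i}$, with $w\in W_0$ and $u$ in the unipotent radical of $P_0$. Its lowest $\mathfrak s$-weight is $w\chi_i$. The component of that weight is a nonzero rational vector with bounded denominators. So it has norm $\gg1$, and this remains true after applying $b^{-1}$. Hence $\ell_P(g)\le(w\omega_i)(p)+O(1)$. If $P\ne Q_i$, then $w\omega_i\ne\omega_i$, so $\omega_i-\alpha_i-w\omega_i$ is a nonnegative combination of simple roots. The second estimate follows.

Thus $\log\h(\Gamma g)=\max_i\chi_i(p)+O(1)$. As $p$ is within bounded distance of the dominant cone, we get $\h\gg1$ and $\|p\|\ll1+\log^+\h(\Gamma g)$. This gives properness. It also gives the injectivity radius, since conjugation by $\exp p$ distorts lengths by at most $e^{O(\|p\|)}$.
\end{proof}

\subsection{Unstable boxes}
Let $U=\{u:a^nua^{-n}\to1\text{ as }n\to\infty\}$ be the unstable subgroup. Let $P_H$ be the group of $g$ for which $a^{-n}ga^n$ is bounded for $n\ge0$. The product $U\times P_H\to G$ is an open embedding. The symbol $B^0$ will denote a compact neighborhood of $1$ in $P_H$.

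Let $B\subset U$ be the exponential of the closed unit ball. Write $B^k$ for its $k$-fold product, and put $B_n=a^nBa^{-n}$. Then $B=B^{-1}$, $B_n\subset B$, and $\vol B_n=e^{-n\hm}\vol B$. A set $E\subset U$ is \emph{$n$-separated} if the sets $uB_n$ with $u\in E$ are disjoint.

\begin{lem}\label{lem:mix}
For every compact $X_0\subset X$ and every neighborhood $O$ of $1$ in $G$, there is $n_0\ge0$ such that $xBa^{n_0}$ meets $yO$ for all $x,y\in X_0$.
\end{lem}

\begin{proof}
Choose $B^0$ and a neighborhood $O'$ of $1$ with $O'a^{-n}(B^0)^{-1}a^n\subset O$ for all $n\ge0$. Each of the sets $xBB^0$ and $yO'$ contains a member of a fixed finite family of nonempty open sets. By the Howe--Moore theorem $T$ is mixing, so $xBB^0a^{n_0}$ meets $yO'$ for some $n_0$ independent of $x$ and $y$.
\end{proof}

\subsection{Entropy}
We need versions of standard arguments of Katok \cite{Kat} and Misiurewicz.

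\begin{lem}\label{lem:katok}
Let $\mu$ be ergodic, $h<h_\mu(T)$, $\epsilon>0$, and let $Z_n\subset X$ satisfy $\mu(Z_n)\to1$. For every $x$ in some nonempty open set and all large $n$, there is an $n$-separated set $E\subset B$ with $\#E\ge e^{hn}$ and the following property. For each $u\in E$ there is $z\in Z_n$ with $d(xua^t,za^t)<\epsilon$ for all $t\ge0$.
\end{lem}

\begin{proof}
Choose $\delta>0$ and a finite partition $\xi$ with $\mu$-null boundary such that $h_\mu(T,\xi)>h+3\delta$. Choose $\eta>0$ so that the set $Y$ of points whose $\eta$-ball meets two elements of $\xi$ satisfies $\mu(Y)\log\#\xi<\delta$. By the Shannon--McMillan--Breiman and Birkhoff theorems we may shrink $Z_n$ so that each of its points lies in an atom of $\bigvee_{t<n}T^{-t}\xi$ of measure at most $e^{-n(h+3\delta)}$, and visits $Y$ at most $\delta n/\log\#\xi$ times before time $n$. A subset of $Z_n$ whose points stay $\eta$-close for $0\le t<n$ then meets at most $e^{\delta n}$ atoms. So it has measure at most $e^{-n(h+2\delta)}$.

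Take $B^0$ with $a^{-t}B^0a^t$ inside the $\epsilon$-ball for all $t\ge0$. For $x$ near a point of the support, $\mu(xBB^0)>0$. Let $E$ be a maximal $n$-separated subset of $\{u\in B:xuB^0\cap Z_n\ne\emptyset\}$. The sets $xuB_n^2B^0$ with $u\in E$ cover $Z_n\cap xBB^0$. Each splits into $O_\eta(1)$ sets whose points stay $\eta$-close for $0\le t<n$. Hence $\#E\gg_{x,\eta} e^{n(h+2\delta)}$.
\end{proof}

Put $V_{M,n}(x)=\#\{t\in\Z: 0\le t<n,\ xa^t\in X_{\ge M}\}$.

\begin{lem}\label{lem:upper}
There is a constant $C_0>1$ with the following property. Suppose that $\int_{B^2}e^{\kappa V_{M,n}(xu)}du\ll_{x,M} e^{\sigma n}$ for all $n$ and a dense set of $x$. Then every invariant probability measure satisfies $h_\mu(T)\le\hm-\kappa\mu(X_{\ge C_0M})+\sigma$.
\end{lem}

\begin{proof}
By ergodic decomposition we may assume that $\mu$ is ergodic. Let $\theta<\mu(X_{\ge C_0M})$ and $h<h_\mu(T)$. Apply Lemma~\ref{lem:katok} with $\epsilon=1$ and $Z_n=\{V_{C_0M,n}\ge\theta n\}$. For suitable $C_0$ we have $V_{M,n}\ge\theta n$ on $xuB_n$ for every $u\in E$. So the integral is $\gg e^{n(h-\hm+\kappa\theta)}$.
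\end{proof}

\begin{lem}\label{lem:lower}
Let $x\in X$, and let $E_k\subset B^3$ be $n_k$-separated with $n_k\to\infty$. Suppose that the points $xua^t$ with $u\in E_k$ and $0\le t\le n_k$ lie in one compact set for all $k$, and that $V_{M,n_k}(xu)\ge\theta n_k$. Then some invariant probability measure $\mu$ has $\mu(X_{\ge M})\ge\theta$ and $h_\mu(T)\ge\limsup_k n_k^{-1}\log\#E_k$.
\end{lem}

\begin{proof}
Let $\eta$ be small compared with the injectivity radius of the compact set. Keeping a fixed proportion of $E_k$, we may assume that its diameter is less than $\eta$. For distinct $u,u'\in E_k$ there is a first integer $t\le n_k$ with $d(a^{-t}u^{-1}u'a^t,1)\ge\eta$. This distance is $O(\eta)$, so it equals $d(xua^t,xu'a^t)$. Thus $xE_k$ is $(n_k+1,\eta)$-separated in the usual sense. By Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wal}, applied to the one-point compactification, a suitable limit of the averages over these orbit segments has the stated entropy. It is supported in the compact set and gives the closed set $X_{\ge M}$ mass at least $\theta$.
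\end{proof}

\section{Polytopes of exponents}\label{sec:poly}

For $\lambda\in\mathfrak a^*$ let $\Phi(\lambda)=\max_{w\in W}(-\lambda)(wH)$, and put
\begin{equation}\label{eq:Pi}
\Pi=\{\psi\in\mathfrak s^*:\Phi(\rho-\rho_0+\psi)\le h_\infty-\rho(H)\}.
\end{equation}
We will see that a height function with exponent $\nu$ contracts at rate $\kappa$ when $\rho_0-\nu\in\Pi$. The set $\Pi$ is convex, and it is $W_0$-invariant by \S\ref{sec:roots}. Linear programming duality gives
\begin{equation}\label{eq:dual}
\min_{\beta\in\R}\Phi(\rho-\beta\omega_i)=\max\{-\rho(Y):Y\in\conv(WH),\ \omega_i(Y)=0\}.
\end{equation}
So $\Pi$ meets each line $\rho_0+\R\omega_i$. In other words, each maximal parabolic subgroup has a good exponent. The next proposition provides exponents that are also compatible with passing from one cusp to another.

\begin{prop}\label{prop:poly}
Let $\Pi\subset\mathfrak s^*$ be any convex $W_0$-invariant set that meets every line $\rho_0+\R\omega_i$. There is a compact convex polytope $D\subset\mathcal C$ such that:
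\begin{enumerate}
\item $D$ is a neighborhood of $0$ in $\mathcal C$;
\item if $\nu\in D$, $\epsilon>0$, and $\nu-\epsilon\alpha_j\in\mathcal C$, then $\nu-\epsilon\alpha_j\in D$;
\item $\rho_0-\nu\in\Pi$ for every nonzero vertex $\nu$ of $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Recall that if $\psi,\psi'$ are dominant and $\psi-\psi'$ is a nonnegative combination of simple roots, then $\psi'\in\conv(W_0\psi)$. We then say that $\psi$ \emph{dominates} $\psi'$.

For $J\subset\{1,\dots,r\}$, consider the subsystem spanned by the $\alpha_j$ with $j\in J$. Let $\rho_J$ be half the sum of its positive roots, with multiplicities, and let $w_J$ be its longest Weyl element. Write $\hat\imath$ for the complement of $\{i\}$. Then $\rho_{\hat\imath}$ is the point of $\rho_0+\R\omega_i$ orthogonal to $\omega_i$. If $w_0$ is the longest element of $W_0$ and $-w_0\omega_i=\omega_j$, then
\begin{equation}\label{eq:opp}
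w_{\hat\jmath}\,w_0(\rho_{\hat\imath}+t\omega_i)=\rho_{\hat\jmath}-t\omega_j .
\end{equation}
By convexity, $\rho_{\hat\imath}\in\Pi$ whenever $-w_0\omega_i=\omega_i$.

\smallskip
\emph{Case 1: $w_0=-1$.} Here all $\rho_{\hat\imath}$ lie in $\Pi$, and we use nothing else. Let $D$ be the set of $\nu\in\mathcal C$ for which $\rho_0-\nu=\sum_j y_j\alpha_j$ with all $y_j\ge0$. Properties (1) and (2) are clear. If $y_j=0$, then $\nu(\alpha_j^\vee)\ge\rho_0(\alpha_j^\vee)>0$. So at a vertex exactly one of $y_j$ and $\nu(\alpha_j^\vee)$ vanishes for each $j$. It follows that the nonzero vertices have the form $\rho_0-\rho_J$ with $J$ proper. For $i\notin J$ we have $\rho_J=\frac12(\rho_{\hat\imath}+w_Jw_{\hat\imath}\rho_{\hat\imath})\in\Pi$, which proves (3).

The remaining root systems are $D_{2k+1}$ with $k\ge2$, $A_{n-1}$ with $n\ge3$, and $E_6$. In these all roots have the same multiplicity. After rescaling $\Pi$ and $D$, we may assume that $\rho_0=\sum_i\omega_i$.

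\smallskip
\emph{Case 2: $D_{2k+1}$.} The map $-w_0$ moves only the two spin nodes. For both of them, $\rho_{\hat\imath}$ is conjugate to $(k,k,k-1,k-1,\dots,1,1,0)$. The point $\rho_{\hat1}\in\Pi$ is conjugate to $(2k-1,2k-2,\dots,1,0,0)$. Subtract the first vector from the second. The first $2k-1$ entries of the difference are nonnegative, the last is $0$, and the sum is $k(k-2)\ge0$. So the second vector dominates the first, all $\rho_{\hat\imath}$ lie in $\Pi$, and the argument of Case 1 applies.

\smallskip
In the last two cases $D$ will be a simplex $\{\sum_i\nu_i\omega_i:\nu_i\ge0,\ \sum_i\nu_iu_i\le1\}$. It has the three properties if the numbers $u_i>0$ satisfy
\begin{equation}\label{eq:simplex}
2u_i\ge\sum_{j\sim i}u_j\quad\text{and}\quad\rho_0-\omega_i/u_i\in\Pi\qquad\text{for all }i,
\end{equation}
where $\sim$ denotes adjacency in the Dynkin diagram.

\smallskip
\emph{Case 3: $A_{n-1}$.} Choose $m$ with $\rho_0-m\omega_1\in\Pi$. By \eqref{eq:opp} this is equivalent to $\rho_0-(n-m)\omega_{n-1}\in\Pi$. For $m<1$ the point $\rho_0-m\omega_1$ dominates $\rho_0-\omega_1$, and similarly at the other end. So we may assume that $1\le m\le n-1$. Put
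\[
u_i=\min\Big(\frac im,\frac{n-i}{n-m}\Big).
\]
For integral $m$ these are the reciprocals of the exponents in \cite{KKLM}. The first condition in \eqref{eq:simplex} holds by concavity. By the diagram symmetry it suffices to check the second for $i\le m$.

Modulo constants, write $\rho_0=(-1,\dots,-n)$ and $\omega_i=e_1+\dots+e_i$. Let $S_k=-(1+\dots+k)$. For $k<n$, the $k$ largest entries of $\rho_0-m\omega_1$ sum to $S_k-\min(k,m)$. Now take $k$ entries of $\rho_0-\frac mi\omega_i$, of which $j$ are among the first $i$. Their sum is at most
\[
S_k-\frac{jm}i-(k-j)(i-j).
\]
This equals $S_k-m$ if $j=i$, and is at most $S_k-k$ if $j<i$. The two vectors have the same total sum. So $\rho_0-m\omega_1$ majorizes $\rho_0-\frac mi\omega_i$, which therefore lies in $\Pi$.

\smallskip
\emph{Case 4: $E_6$.} Number the nodes so that $1,3,4,5,6$ is a chain and $2\sim4$, and let roots have length $\sqrt2$. Then
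\[
(\langle\rho_0,\omega_i\rangle)_i=(8,11,15,21,15,8),\qquad(\|\omega_i\|^2)_i=(\tfrac43,2,\tfrac{10}3,6,\tfrac{10}3,\tfrac43),\qquad\|\rho_0\|^2=78.
\]
By \eqref{eq:opp}, $\Pi$ contains $\rho_0-\frac{11}2\omega_2$, and for some $m$ it contains both $\rho_0-m\omega_1$ and $\rho_0-(12-m)\omega_6$. By the diagram symmetry we may assume that $m\le6$.

Write the dominant conjugate of $\rho_0-m\omega_1$ as $\rho_0-\lambda(m)$. For $m\le1$ we have $\lambda(m)=m\omega_1$. As $m$ passes $1,\dots,5$ we apply in turn $s_1$, $s_3$, $s_4$, $s_2s_5$, $s_4s_6$, where the $s_i$ are the simple reflections. This shows that $\lambda$ is affine between consecutive integers and takes the following values.
\[
\begin{array}{c|c|c}
m&\lambda(m)&3\lambda(m)\text{ in the basis }\alpha_1,\dots,\alpha_6\\\hline
1&\omega_1&(4,3,5,6,4,2)\\
2&\omega_3&(5,6,10,12,8,4)\\
3&\omega_4&(6,9,12,18,12,6)\\
4&\omega_2+\omega_5&(7,12,14,21,16,8)\\
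5&\omega_4+\omega_6&(8,12,16,24,17,10)\\
6&\omega_3+\omega_5&(9,12,18,24,18,9)
\end{array}
\]
All coordinates are nondecreasing for $m\le5$, so by dominance we may assume that $5\le m\le6$. The numbers $\langle\rho_0-\lambda(m),\omega_i\rangle$ are then at least $5,7,9,13,9,\frac{14}3$, and so exceed $4\|\omega_i\|$. Hence $\rho_0-\lambda(m)$ dominates every dominant vector of norm at most $4$, and $\Pi$ contains the ball of radius $4$. Put
\[
u_1=\tfrac1m,\quad u_6=\tfrac1{12-m},\quad u_2=\tfrac2{11},\quad u_4=\tfrac4{11},\quad u_3=\tfrac{u_1+u_4}2,\quad u_5=\tfrac{u_4+u_6}2 .
\]
We have $u_1,u_6\ge\frac17$, $u_1+u_6\le\frac{12}{35}<\frac4{11}$, and $\frac14<u_3,u_5<\frac27$. These bounds give the first condition in \eqref{eq:simplex}. The second is already known for $i=1,2,6$. For the other nodes it follows from
\[
\|\rho_0-\omega_4/u_4\|^2=\tfrac{63}8<16,\qquad\|\rho_0-\omega_i/u_i\|^2=\tfrac{21}2+\tfrac{10}3\big(\tfrac92-\tfrac1{u_i}\big)^2<16\quad(i=3,5).\qedhere
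\]
\end{proof}

\begin{rem}\label{rem:examples}
Let $\rho_i^+$ be the dominant conjugate of $\rho-\chi_i/2$, the half sum of positive roots of the Levi factor of $P_i$. In Cases 1 and 2, the proof and \eqref{eq:dual} give
\[
h_\infty=\rho(H)+\max_i\rho_i^+(H).
\]
For $\Sp_{2d}$ we have $\rho=(d,\dots,1)$, and $\rho_1^+=(d-1,\dots,0)$ dominates the other $\rho_i^+$. For $\SL_d$, Case 3 uses only the line with $i=1$, so the maximum in \eqref{eq:hinf} is attained there. The function $\Phi(\rho-m\omega_1)$ is affine between integers, and $\rho-m\omega_1$ is conjugate to $\rho-\omega_m$ for $m=1,\dots,d-1$. So $\kappa=\max_m\omega_m(-w_0H)$. These are the values stated in the introduction.
\end{rem}

\section{Main Proposition and Height Functions}\label{sec:mainprop}

\begin{prop}\label{prop:main}
There are $c,C>0$ such that for all large $M$, all $x\in X$, and all $n\ge0$,
\[
\int_{B^2}e^{\kappa V_{M,n}(xu)}\,du\ll_M\h(x)^C\exp(nM^{-c}).
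\]
\end{prop}

\subsection{A family of height functions}
Take $D$ from Proposition~\ref{prop:poly} for the set \eqref{eq:Pi}. Let $\tau>0$ be a large parameter, and define $p_\tau\in\mathfrak s$ by $\alpha_i(p_\tau)=\tau$ for all $i$. Let $\mathcal F$ be the set of functions on $G$ of the form
\[
f_{Q,\nu}=\exp\Big(\sum_i\nu_i\ell_{Q_i}-\nu(p_\tau)\Big),
\]
where $Q$ is a minimal $\Q$-parabolic subgroup and $\nu=\sum_i\nu_i\omega_i$ is a vertex of $D$. Equal functions are counted once. The vertex $0$ gives the constant function $1$. Put $F=\sup_{f\in\mathcal F}f$. The logarithms of all these functions are Lipschitz, uniformly in $\tau$. Since $D$ has a nonzero vertex on each ray $\R_+\omega_i$, there are $c',C>0$ with
\begin{equation}\label{eq:Fht}
\max\big(1,e^{-C\tau}\h(\Gamma g)^{c'}\big)\le F(g)\ll\h(\Gamma g)^C.
\end{equation}

\begin{lem}\label{lem:contract}
There is $d\ge0$ such that for all nonconstant $f\in\mathcal F$, all $g\in G$, and all $t\ge0$,
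\[
\int_Bf(gua^t)\,du\ll(1+t)^de^{-\kappa t}f(g).
\]
\end{lem}

\begin{proof}
For $f=f_{Q,\nu}$ there is $k_0\in K$, depending on $g$, with $f(gh)=f(g)e^{\nu(\A(k_0h))}$ for all $h\in G$. Replacing $u$ by an element of $uB^0$ changes $f(gua^t)$ by a bounded factor. Hence
\[
\frac1{f(g)}\int_Bf(gua^t)\,du\ll\int_{KBB^0}e^{\nu(\A(ha^t))}dh\ll\int_Ke^{\nu(\A(ka^t))}dk,
\]
where the last step uses the Iwasawa decomposition of $h$. By Kostant's convexity theorem \cite{Kos}, $\A(ka^t)\in t\conv(WH)$. So property (3) of $D$ gives
\[
(\nu-\rho)(\A(ka^t))\le t\Phi(\rho-\nu)\le t(h_\infty-\rho(H)).
\]
The lemma now follows from Harish-Chandra's estimate $\int_Ke^{\rho(\A(ka^t))}dk\ll(1+t)^de^{-t\rho(H)}$; see \cite[Proposition 7.15]{Kna}.
\end{proof}

\begin{lem}\label{lem:few}
There is $\epsilon>0$ such that for each $g\in G$, all but $O(1)$ functions $f\in\mathcal F$ satisfy $f(g)\ll e^{-\epsilon\tau}F(g)$. The constants do not depend on $\tau$.
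\end{lem}

\begin{proof}
Let $2\epsilon$ be the least positive coordinate $\nu_j$ of a vertex of $D$. Take $Q$ and $p$ from Lemma~\ref{lem:red}. The finitely many functions $f_{Q,\nu}$ show that
\[
\log F(g)\ge\max_{\nu\in D}\nu(p-p_\tau)-O(1).
\]
Any other function $f=f_{Q',\nu}$ has an index $j$ with $\nu_j>0$ and $Q'_j\ne Q_j$. By Lemma~\ref{lem:red},
\[
\log f(g)\le\nu(p-p_\tau)-\epsilon\alpha_j(p)+O(1)=(\nu-\epsilon\alpha_j)(p-p_\tau)-\epsilon\tau+O(1).
\]
The weight $\nu-\epsilon\alpha_j$ is dominant, so it lies in $D$ by property (2).
\end{proof}

In particular, for large $\tau$ the supremum defining $F$ is attained.

\subsection{Proof of Main Proposition}
We trace the largest function backwards in time until it becomes small compared with $F$. Each such return gains a power of $M$.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $\zeta=e^{-\epsilon\tau/2}$. For large $\tau$, Lemma~\ref{lem:few} shows that only $O(1)$ functions satisfy $f\gg\zeta F$ at a given point. Define
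\[
\phi=\kappa\min\big(1,\log^+(\zeta F)\big),\qquad\Theta_n(g)=\exp\sum_{t=0}^{n-1}\phi(ga^t).
\]
The function $\phi$ is uniformly Lipschitz, and for $v\in B_s$ the distances $d(a^{-t}va^t,1)$ with $0\le t<s$ have bounded sum. So $\Theta_s(gv)\asymp\Theta_s(g)$ for $v\in B_s$. Put
\[
I_n=\sup_{g\in G}\frac1{F(g)}\int_B\Theta_n(gu)F(gua^n)\,du.
\]
This is finite. Since $B^2$ is covered by finitely many translates of $B$, the same expression with $B^2$ in place of $B$ is $\ll I_n$. We claim that, uniformly in $\tau$,
\begin{equation}\label{eq:renewal}
I_n\ll(1+n)^d+\zeta\sum_{s=0}^{n-1}(n-s)^dI_s .
\end{equation}

Let $\kappa_f=\kappa$ for nonconstant $f$, and $\kappa_f=0$ for $f=1$. Wherever $f\ge\zeta F$ we have $\phi\le\kappa_f$. By Lemma~\ref{lem:contract}, every $f\in\mathcal F$ satisfies
\begin{equation}\label{eq:both}
\int_Be^{\kappa_ft}f(yva^t)\,dv\ll(1+t)^df(y).
\end{equation}
Given $u\in B$, choose $f$ with $f(gua^n)=F(gua^n)$.

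Suppose first that $f\ge\zeta F$ at $gua^t$ for all $t=0,\dots,n$. Then $\Theta_n(gu)\le e^{\kappa_fn}$, and $f$ is one of the $O(1)$ functions with $f(g)\gg\zeta F(g)$. By \eqref{eq:both} these $u$ contribute $\ll(1+n)^dF(g)$ to the integral.

Otherwise let $s<n$ be the last integer time at which $f<\zeta F$. Then $f\asymp\zeta F$ at $gua^s$, and $\Theta_n(gu)\ll\Theta_s(gu)e^{\kappa_f(n-s)}$. So these $u$ contribute $\ll\int_B\Psi(u)\,du$, where
\[
\Psi(u)=\Theta_s(gu)\sum_{f:\ f(gua^s)\asymp\zeta F(gua^s)}e^{\kappa_f(n-s)}f(gua^n).
\]
Since $B\subset B^2a^sva^{-s}$ for every $v\in B$, we have
\[
\int_B\Psi(u)\,du\ll\int_{B^2}\int_B\Psi(ua^sva^{-s})\,dv\,du .
\]
Fix $u\in B^2$ and put $y=gua^s$. Every $f$ occurring in the inner integral has $f(y)\asymp\zeta F(y)$, so there are $O(1)$ of them. By \eqref{eq:both} the inner integral is $\ll\zeta(n-s)^d\Theta_s(gu)F(gua^s)$. Integrating over $u$ and summing over $s$ proves \eqref{eq:renewal}.

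For $0<\sigma<1$ we have $\sum_{k\ge1}k^de^{-\sigma k}\ll\sigma^{-d-1}$. Let $\sigma$ be a sufficiently large constant multiple of $\zeta^{1/(d+1)}$. Then \eqref{eq:renewal} gives
\[
e^{-\sigma n}I_n\le O_\sigma(1)+\tfrac12\max_{s<n}e^{-\sigma s}I_s,
\]
and hence $I_n\ll_\sigma e^{\sigma n}$.

Finally, let $\tau$ be a small fixed multiple of $\log M$. For large $M$, \eqref{eq:Fht} gives $\zeta F\ge e$ on $X_{\ge M}$, so that $\Theta_n\ge e^{\kappa V_{M,n}}$. Also $\sigma\le M^{-c}$ for some $c>0$. The proposition follows from $1\le F\ll\h^C$.
\end{proof}

\section{Proof of the upper bounds}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:main} and Lemma~\ref{lem:upper} with $M/C_0$ in place of $M$, and decrease $c$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:limit}]
Fix a large $M_1$ and put $\sigma=M_1^{-c}$. Implied constants may now depend on $M_1$. Let $M$ be much larger than $M_1$, with $\mu(\{\h=M\})=0$. By Lemma~\ref{lem:red} we can choose $\epsilon=M^{-O(1)}$ much smaller than the injectivity radius on $\{\h\le2M\}$. Let $\xi=\{A_\infty,A_1,\dots,A_k\}$ be a partition with $\mu$-null boundary, in which $A_\infty=X_{\ge M}$ and the other sets have diameter less than $\epsilon$. For a suitable constant $C_1>1$, an orbit can enter $A_\infty$ only from $R_M=\{M/C_1\le\h\le M\}$. We claim that every invariant probability measure $\lambda$ satisfies
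\begin{equation}\label{eq:tail}
h_\lambda(T)\le h_\lambda(T,\xi)+(h_\infty+\sigma)\lambda(X_{\ge M})+O(\log M)\,\lambda(R_M).
\end{equation}

For a word $w$ of length $n$, consider the set of $u\in B$ such that $xua^t$ is within $\epsilon$ of $A_{w_t}$ for $0\le t<n$. Let $S_x(w)$ be the least number of left translates of $B_n$ that cover this set, and let $S(w)=\sup_xS_x(w)$. Then $S_x(ww')\le S_x(w)S(w')$.

If $w$ does not contain the letter $\infty$, then $S(w)\le M^{O(1)}$. To see this, divide $B$ into $M^{O(1)}$ sets of diameter less than $\epsilon$, and let $u,u'$ in one of them both follow $w$. Suppose that $d(a^{-t}u^{-1}u'a^t,1)\le3\epsilon$. At the next time this distance is $O(\epsilon)$. If $t+1<n$, it therefore equals the distance in $X$, and so it is again at most $3\epsilon$. By induction $u'\in uB_n$.

If all letters of $w$ after the first are $\infty$, then $S_x(w)\ll\h(x)^Ce^{(h_\infty+\sigma)n}$. Indeed, let $E$ be a maximal $n$-separated set of elements that follow $w$. Then $S_x(w)\ll\#E$, and $V_{M_1,n}\ge n-1$ on $xuB_n$ for $u\in E$. Proposition~\ref{prop:main} gives the bound. If moreover the first letter is not $\infty$, then $S_x(w)=0$ unless $\h(x)\ll M$. So in that case $S(w)\le M^{O(1)}e^{(h_\infty+\sigma)n}$.

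Now cut an arbitrary word into blocks of these kinds. If $w$ contains $l$ letters $\infty$ and has $m$ entries into $A_\infty$, we obtain
\[
S_x(w)\ll_{x,M}M^{O(m)}e^{(h_\infty+\sigma)l}.
\]
It suffices to prove \eqref{eq:tail} for ergodic $\lambda$. Choose $Z_n$ with $\lambda(Z_n)\to1$ so that its points have only $e^{n(h_\lambda(T,\xi)+o(1))}$ different $\xi$-names of length $n$, and visit $X_{\ge M}$ and $R_M$ with the expected frequencies up to $o(1)$. A translate of $B_n$ contains at most one point of an $n$-separated set. So the set $E$ of Lemma~\ref{lem:katok} has at most $\sum_wS_x(w)$ elements, where $w$ runs over these names. This proves \eqref{eq:tail}.

On the one-point compactification, $\mu_j$ converges to $\bar\mu=\mu+(1-\mu(X))\delta_\infty$. Add the point $\infty$ to $A_\infty$. Then $\xi$ has $\bar\mu$-null boundary, so
\[
\limsup_j h_{\mu_j}(T,\xi)\le h_{\bar\mu}(T,\xi)\le h(\mu).
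\]
Together with \eqref{eq:tail} this gives
\[
\limsup_jh_{\mu_j}(T)\le h(\mu)+(h_\infty+\sigma)\big(1-\mu(\{\h<M\})\big)+O(\log M)\,\mu(R_M).
\]
Let $M$ run through a geometric progression of ratio $2C_1$ that avoids the countably many excluded values. The sets $R_M$ are then disjoint, so $\mu(R_M)\log M\to0$ along a subsequence. We conclude by letting $M_1\to\infty$.
\end{proof}

\section{Escaping measures with high entropy}\label{sec:sharp}

\begin{prop}\label{prop:sharp}
For all $M,\delta>0$ there is an invariant probability measure $\lambda$ with $\lambda(X_{\ge M})>1-\delta$ and $h_\lambda(T)>h_\infty-\delta$.
\end{prop}

The proposition gives measures $\lambda_j\to0$ with $\liminf h_{\lambda_j}(T)\ge h_\infty$. Since entropy is affine, the sequence $\mu+(1-\mu(X))\lambda_j$ then completes the proof of Theorem~\ref{thm:limit}.

Choose $i$ and $Y$ attaining the maximum in \eqref{eq:hinf}. Put $P=P_i$ and $P^1=\{p\in P:|\det(\operatorname{Ad}p|\mathfrak n_P)|=1\}$.

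\begin{lem}\label{lem:volume}
There is a compact $\Omega\subset G$ such that $\vol\{g\in\Omega:ga^n\in P^1\Omega\}\gg e^{-\kappa n}$ for all $n\ge0$.
\end{lem}

\begin{proof}
We may take $Y$ to be a vertex of the section $\conv(WH)\cap\ker\chi_i$. Then $Y$ lies on an edge of $\conv(WH)$. The edges are the $W$-translates of the segments joining $H$ to its images under simple reflections. So $Y=\theta H_1+(1-\theta)H_2$ with $0\le\theta\le1$, $H_1\in WH$, and $H_2=s_\alpha H_1$. Here $\alpha$ is a positive real root that is simple for a chamber whose closure contains $H_1$.

Let $\Sigma_1$ be the set of roots that are positive on this chamber and not proportional to $\alpha$. It is $s_\alpha$-invariant. Let $N^\pm\subset N$ correspond to the positive roots in $\pm\Sigma_1$, and let $N_\alpha$ correspond to the positive multiples of $\alpha$. Then $N=N^-N_\alpha N^+$, and Haar measure decomposes accordingly. Let $\rho_1$, $\rho_\alpha$, and $\rho_+$ be the half sums of the roots of $\Sigma_1$, $N_\alpha$, and $N^+$, with multiplicities. We have
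\[
\rho+\rho_1=\rho_\alpha+2\rho_+,\qquad\rho(H)=\rho_1(Y)+\rho_\alpha(H_1),\qquad\rho_\alpha(Y)=(2\theta-1)\rho_\alpha(H_1).
\]
Hence $\rho(H+Y)=2\theta\rho_\alpha(H_1)+2\rho_+(Y)$.

Let $b^\pm$ and $b$ range over fixed compact sets with interior in $N^\pm$ and $N_\alpha\setminus\{1\}$. Define $u\in N$ by
\begin{equation}\label{eq:updown}
ue^{nY}=b^-\,e^{\theta nH_1}\,b\,e^{(1-\theta)nH_2}\,b^+ .
\end{equation}
By the last identity, these $u$ fill a set of volume $\asymp e^{n\rho(H+Y)}$. The Bruhat decomposition in rank one gives $b=\bar b_1\dot s\bar b_2$ with bounded factors, where $\bar b_1,\bar b_2$ lie in the group opposite to $N_\alpha$ and $\dot s$ represents $s_\alpha$. Therefore
\[
e^{\theta nH_1}be^{(1-\theta)nH_2}=\big(e^{\theta nH_1}\bar b_1e^{-\theta nH_1}\big)\,e^{nH_1}\dot s\,\big(e^{-(1-\theta)nH_2}\bar b_2e^{(1-\theta)nH_2}\big).
\]
Both brackets are bounded, since $\alpha(H_1)\ge0\ge\alpha(H_2)$. Also $ue^{nY}\in P^1$, since $\chi_i(Y)=0$.

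Let $G_n$ be the set of all $ue^{nY+Z}k$ with $u$ as in \eqref{eq:updown}, $Z\in\mathfrak a$, $\|Z\|\le1$, and $k\in K$. We have shown that $G_n\subset\Omega_1a^n\Omega_1\cap P^1\Omega_1$ for a fixed symmetric compact neighborhood $\Omega_1$ of $1$. In Iwasawa coordinates the Haar measure has density $e^{-2\rho}$. So $\vol G_n\gg e^{n\rho(H-Y)}=e^{nh_\infty}$.

Consider the pairs $(g,g')\in\Omega_1^2\times G_n$ with $g'\in ga^n\Omega_1^2$. If $g'=b_1a^nb_2$ with $b_1,b_2\in\Omega_1$, then every $g\in b_1(\Omega_1\cap a^n\Omega_1a^{-n})$ gives such a pair. These $g$ have volume $\gg e^{-n\hm}$. So the set of pairs has volume $\gg e^{-\kappa n}$. For fixed $g$ the possible $g'$ have bounded volume, and if there is one, then $ga^n\in P^1\Omega_1^3$. Take $\Omega=\Omega_1^3$.
\end{proof}

\begin{lem}\label{lem:excursion}
For every $M'$ there are a compact $X_0\subset X$ and sets $Z_n\subset X_0\cap X_0a^{-n}$ with $\vol Z_n\gg_{M'}e^{-\kappa n}$, such that $Z_na^t\subset X_{\ge M'}$ for $0\le t\le n$.
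\end{lem}

\begin{proof}
By the theorem of Borel and Harish-Chandra, $\Gamma\cap P$ is a lattice in $P^1$. Choose a compact set $\Omega_P\subset P^1$ whose image $X_P$ carries at least $2/3$ of the invariant probability measure on the orbit $\Gamma P^1\subset X$. Choose $z\in\exp\mathfrak a$ with $d_P(z)$ very small, and put $X_0=X_Pz\Omega$.

Let $g$ be as in Lemma~\ref{lem:volume}, say $ga^n=pg'$ with $p\in P^1$ and $g'\in\Omega$. The function $d_P(ga^t)^2$ is a positive combination of exponentials in $t$, hence convex. It is bounded at $t=0$ and $t=n$, hence on $[0,n]$. So $\h(yzga^t)\gg d_P(z)^{-1}$ for $y\in X_P$ and $0\le t\le n$. For suitable $z$ this exceeds $M'$.

Since $zpz^{-1}\in P^1$, the set of $y\in X_P$ with $yzpz^{-1}\in X_P$ has measure at least $1/3$. For such $y$, both $yzg$ and $yzga^n$ lie in $X_0$. By Fubini's theorem there is one $y$ that works for a set of $g$ of volume $\gg e^{-\kappa n}$. The maps $g\mapsto yzg$ have uniformly bounded multiplicity on $\Omega$, so the image of this set can be taken as $Z_n$.
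\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Fix $B^0$ and a neighborhood $O$ of $1$ with $O^{-1}O\subset BB^0$. Let $M'$ be a large multiple of $M$, and take $X_0$ and $Z_n$ from Lemma~\ref{lem:excursion}. Let $X_1$ be a compact set containing $X_0a^{-t}(B^0)^{-1}a^t$ for all $t\ge0$. Take $n_0$ from Lemma~\ref{lem:mix} for $X_1$ and $O$, and put $n'=n+n_0$.

Choose $y\in X_0$ with $\vol(Z_n\cap yO)\gg_{M}e^{-\kappa n}$. For $x\in X_1$ choose $u_0\in B$ with $xu_0a^{n_0}\in yO$. Every point of $Z_n\cap yO$ lies in $xu_0a^{n_0}u_1B^0$ for some $u_1\in B$, and the $u_1$ that occur have volume $\gg_Me^{-\kappa n}$. The elements $v=u_0a^{n_0}u_1a^{-n_0}\in B^2$ satisfy
\[
xva^{n'}\in X_1,\qquad\h(xva^t)\gg M'\quad(n_0\le t\le n').
\]
By comparing volumes we can select a set $E(x)$ of $\gg_Me^{nh_\infty}$ of them, such that $a^{-n'}v^{-1}v'a^{n'}\notin B^8$ for distinct $v,v'\in E(x)$.

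Fix $x_0\in X_1$. Choose successively $v_j\in E(x_j)$ and $x_{j+1}=x_jv_ja^{n'}$, and form the products
\[
u=v_0\,(a^{n'}v_1a^{-n'})\cdots(a^{(k-1)n'}v_{k-1}a^{-(k-1)n'}).
\]
For large $n$ we have $a^{n'}B^3a^{-n'}\subset B$, so all such products lie in $B^3$. It follows that $x_0ua^{jn'+t}\in x_jv_ja^tB^3$ for $0\le t\le n'$ and $j<k$. These orbit segments therefore stay in a compact set independent of $k$, and $V_{M,kn'}(x_0u)\ge kn$.

If the choices for $u$ and $u'$ first differ at step $j$, then $a^{-(j+1)n'}u^{-1}u'a^{(j+1)n'}\notin B^2$. So the products are $kn'$-separated. Lemma~\ref{lem:lower} gives $\lambda$ with $\lambda(X_{\ge M})\ge n/n'$ and $h_\lambda(T)\ge(nh_\infty-O_M(1))/n'$. Now take $n$ large.
\end{proof}

\section{The error term for three-dimensional lattices}\label{sec:SL3}

In this section we prove Theorem~\ref{thm:SL3}. The height is that of Theorem~\ref{thm:EK}, to which the lemmas of \S\ref{sec:prelim} apply equally. We have $\hm=3$ and $\kappa=1$. We identify $U$ with $\R^2$ and take $B$ to be the unit disc.

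\subsection{Vectors and planes}
An \emph{object} of a lattice $\Lambda$ is either a primitive vector $v=(v',v_3)\in\Lambda$, or a plane, represented by a primitive vector $w=(w',w_3)$ of the dual lattice. Here $v',w'\in\R^2$, and signs are ignored. We call $v$ and $w$ \emph{incident} if $v\cdot w=0$. Their \emph{sizes} in $\Lambda ua^t$ are
\[
|v|_t=\max\big(e^{t/2}|v'+v_3u|,\,e^{-t}|v_3|\big),\qquad|w|_t=\max\big(e^{-t/2}|w'|,\,e^t|w_3-w'\cdot u|\big).
\]
The height is comparable to the inverse of the smallest size. A vector first \emph{shrinks} at rate $1$ and then \emph{grows} at rate $1/2$. A plane shrinks at rate $1/2$ and then grows at rate $1$. We use three elementary facts.

\begin{enumerate}
\item[(a)] A vector and a plane whose sizes have product less than $1/2$ are incident. A vector cannot shrink while an incident plane grows. Both statements follow from the formula for $v\cdot w\in\Z$.
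\item[(b)] Two distinct objects of the same kind are incident to a unique object, whose size is $\ll$ the product of theirs. The objects incident to $o$ are the primitive vectors of a planar lattice of covolume $\asymp|o|_t$. So $O(1)$ of them have size $\ll|o|_t^{1/2}$.
\item[(c)] Call a dyadic square of side $e^{-3s/2}$ a square of \emph{level} $s$. Sizes at time $s$ vary by a bounded factor on it. For $t\ge s$, its subsquares of level $t$ on which $|o|_t\ll\varrho$ fill a proportion
\[
\ll e^{-(t-s)}(\varrho/|o|_s)^{k(o)},
\]
where $k(o)=2$ for vectors and $k(o)=1$ for planes.
\end{enumerate}
To check (c), suppose first that $|o|_s$ is comparable to the shrinking term in its definition. Then the subsquares lie in a disc of radius $\ll\varrho e^{-t/2}/|v_3|$, or in a strip of width $\ll\varrho e^{-t}/|w'|$, and the bound follows. Otherwise $o$ grows from time $s$ on, and there are no such subsquares unless the bound is $\gg1$.

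\subsection{The upper bound}
Call an object \emph{short} when its size is at most $1/M$. Let $\mathcal V(u)$ be the length of the set of $t\in[0,n]$ for which $\Z^3ua^t$ has a short object. We will show that, for a large absolute constant $A$ and $\epsilon=A/M$,
\begin{equation}\label{eq:SL3}
\int_{[0,1]^2}e^{\mathcal V(u)-\epsilon n}du\le2 .
\end{equation}
This suffices. Indeed, $V_{CM,n}(\Z^3u)\le\mathcal V(u)$ for a suitable $C$, the function $\mathcal V$ is $\Z^2$-periodic, and the points $\Z^3u_0a^{n_0}$ are dense by Lemma~\ref{lem:mix}. So Lemma~\ref{lem:upper} gives $\varphi(M)\ll1/M$.

\subsubsection{Chains of objects}
We refine the marked times of \cite{EK}. For each $u$ we choose objects $o_1,o_2,\dots$, where $o_j$ is short exactly on $[b_j,b_j']$. Put $b_0'=0$. If some object is short on an interval $[b_j',b_j'+\delta]$, then by (b) there is one of the kind opposite to $o_j$, and we take it as $o_{j+1}$. Otherwise $o_{j+1}$ is a first object to become short after $b_j'$. We stop once all times in $[0,n]$ with a short object are covered.

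Say that $o_j$ and $o_{j+1}$ are \emph{linked} if $|o_{j+1}|\le M^{-2/3}$ at time $b_j'$. By (a) and (b), linked objects are of opposite kinds and incident. A \emph{cluster} is a maximal run of linked objects. If $o_j$ begins a cluster, then no object is short during $(b_{j-1}',b_j)$.

We attach a time $s_j$ to each object. For the first object of a cluster, $s_j=b_j$. If $o_j$ and $o_{j+1}$ are linked, then $s_{j+1}$ is the first time $\ge\max(s_j,b_j)$ at which $|o_{j+1}|^2\le|o_j|$. By induction $s_{j+1}\le b_j'$. We call the link \emph{immediate} if $s_{j+1}=\max(s_j,b_j)$.

\begin{lem}\label{lem:immediate}
For large $M$, only the first link of a cluster can be immediate.
\end{lem}

\begin{proof}
Let $o_{j-1},o_j,o_{j+1}$ lie in one cluster. By (b), $|o_{j+1}|\gg|o_j|/|o_{j-1}|$ at all times.

Suppose that $s_j\le b_j$. Then $b_{j-1}\le b_j$. If $b_{j-1}'<b_j$, the product $|o_{j-1}||o_j|$ is constant between these two times. In any case $|o_{j-1}|\le M^{-2/3}$ at time $b_j$. So $|o_{j+1}|\gg M^{-1/3}$ while $|o_j|=1/M$, and the link is not immediate.

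Suppose that $s_j>b_j$. If the previous link were immediate, then by induction $o_{j-1}$ would begin the cluster, and $s_j=b_{j-1}\le b_j$. So it is not, and $|o_{j-1}|=|o_j|^2$ at time $s_j$. At that time $o_j$ is short, so $|o_{j+1}|\gg M$.
\end{proof}

At a link that is not immediate, the ratio $|o_{j+1}|^2/|o_j|$ decreases to $1$ at time $t=s_{j+1}$. Write $|o_{j+1}|_t=\varrho$ and $|o_j|_t=\varrho^2$. Comparing rates and using (a), we find the following.
\begin{itemize}
\item If $o_j$ is a plane $w$, then it shrinks up to time $t$. So $\varrho^2=e^{-t/2}|w'|$ is determined by $o_j$ and $t$.
\item If $o_j$ is a vector, then it grows from time $t$ on, and $o_{j+1}$ shrinks up to time $t$. So $b_j'=t-2\log(M\varrho^2)$ and $b_{j+1}=t+2\log(M\varrho)$. No object is short during a gap of length $2\log^+(M^2\varrho^3)$ after $b_j'$.
\end{itemize}

\subsubsection{Summing over chains}
The \emph{checkpoints} of $u$ are the time $0$, the times $s_j$, and the final time $\min(b_j',n)$ of each cluster. At each checkpoint we round the time down to a level and record the square of that level containing $u$. We also record the kind of step that led to it, and at $s_j$ we record $o_j$. The \emph{value} of the checkpoint $s_j$ is $(M|o_j|)^{-k(o_j)}$, computed at the rounded time and at the center of the square. The other checkpoints have value $1$.

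Consider a step from a checkpoint with level $s$, square $\Delta$, and value $f$ to one with level $t$, square $\Delta'$, and value $f'$. We give it the weight
\[
\frac{\vol\Delta'}{\vol\Delta}\cdot\frac{f'}f\cdot e^{-\epsilon(t-s)}\cdot\gamma .
\]
Here $\gamma=1$ for a step that enters a cluster, and $\gamma=e^{t-s}\min(1,(M^2\varrho^3)^{-2})$ for a non-immediate link from a vector to a plane. For all other steps $\gamma=e^{t-s}$.

The volumes and the values telescope. So, up to a bounded factor per step, the product of the weights is at least $e^{\mathcal V(u)-\epsilon n}$ times the area of the last square. The integral in \eqref{eq:SL3} is therefore bounded by the sum of these products over all records, with the same factors. We fix a checkpoint and sum the weights of the possible next steps.

\emph{Entering a cluster.} At time $s$ all sizes are $\gg1/M$. So the number of objects of size $\asymp R$ is $\ll1+MR^2+R^3$. The new object has size $R\gg M^{-2/3}$ and shrinks until time $t$. Thus $e^{t-s}\asymp MR$ for a vector and $e^{t-s}\asymp(MR)^2$ for a plane. In both cases (c) gives a proportion $\ll(MR)^{-3}$, and $f'\asymp f=1$. Summing over dyadic $R$, the total is
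\[
\ll\sum_{R\gg M^{-2/3}}(1+MR^2+R^3)(MR)^{-3-\epsilon}\ll M^{-3}(M^2+M^{5/3}+\epsilon^{-1})\ll M^{-1}.
\]

\emph{An immediate link.} By Lemma~\ref{lem:immediate} we have $t=s$, $f\asymp1$, and $f'\ll1$. By (b) there are $O(1)$ choices. The total is $\ll1$.

\emph{Any other link.} Fix $t$ and the dyadic range of $\varrho$. By (b), each square $\Delta'$ allows $O(1)$ new objects. By (c), links from a plane to a vector contribute
\[
\ll e^{-\epsilon(t-s)}\frac{M\varrho^2}{(M\varrho)^2}=e^{-\epsilon(t-s)}M^{-1},
\]
and only $O(1)$ ranges of $\varrho$ occur for each $t$. Links from a vector to a plane contribute
\[
\ll e^{-\epsilon(t-s)}M\varrho^3\min\big(1,(M^2\varrho^3)^{-2}\big).
\]
The sum of this over dyadic $\varrho$ is again $\ll e^{-\epsilon(t-s)}M^{-1}$. Summing over $t$, the total is $\ll(\epsilon M)^{-1}=1/A$.

\emph{Leaving a cluster.} The current object is short at time $t$. By (c), each $t$ contributes $\ll e^{-\epsilon(t-s)}$. The total is $\ll\epsilon^{-1}$.

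A cluster has one entry, at most one immediate link, any number of other links, and one exit. So the sum over all possible clusters is
\[
\ll M^{-1}\epsilon^{-1}\sum_{k\ge0}O(1/A)^k,
\]
which is at most $1/2$ for large $A$. Summing over the number of clusters proves \eqref{eq:SL3}.

\subsection{The lower bound}
We use the two-step construction developed for Dirichlet-improvable pairs in \cite{Che,CC,YZ}: choose a vector in the current plane, then a new plane through that vector. The scale differs here because short planes also count towards the height.

Put $\varrho=c_0M^{-2/3}$ and $L=C_2\varrho^{-3/2}\asymp M$, where $c_0$ is a small and $C_2$ a large absolute constant. Let $\mathcal S$ be the set of lattices that have an incident pair $v,w$ with
\[
w_3=0,\qquad\varrho\le|w'|\le2\varrho,\qquad\varrho^2\le\max(|v'|,|v_3|)\le2\varrho^2 .
\]
This set is relatively compact.

We use the following standard consequence of M\"obius inversion; see for instance \cite[\S2]{YZ}. In a planar lattice with successive minima $\lambda_1\le\lambda_2$, the $R$-dilate of a fixed rectangle or annulus contains $\gg R^2/(\lambda_1\lambda_2)$ primitive vectors, provided that $R$ is much larger than $\lambda_2\log(2+R/\lambda_1)$.

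Let $\Lambda\in\mathcal S$. Let $R\in[e^{L/8},e^{L/4}]$ be a power of $2$, and let $t\in[L,2L]$ be a multiple of $4$. We make three choices.
\begin{enumerate}
\item Choose a vector $\tilde v$ incident to $w$ with $R\le\tilde v_3<2R$ and $|\tilde v'|\le R/2$. The lattice in the plane $w$ has minima $\asymp\varrho^2$ and $\asymp\varrho^{-1}$. So there are $\gg R^2/\varrho$ choices. Put $u_*=-\tilde v'/\tilde v_3$.
\item Choose a plane $\tilde w$ incident to $\tilde v$ with $\varrho\le e^{-t/2}|\tilde w'|\le2\varrho$. The possible $\tilde w'$ are primitive vectors of a planar lattice of covolume $\tilde v_3$ with shortest vector $w'$. So there are $\gg\varrho^2e^t/R$ choices.
\item Put $\delta=\varrho^2e^{-t/2}/\tilde v_3$. On the line through $u_*$ perpendicular to $\tilde w'$, choose $u$ with $\delta\le|u-u_*|\le2\delta$ from a grid of spacing $e^{-3t/2}$. There are $\gg\varrho^2e^t/R$ choices.
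\end{enumerate}
This gives $\gg\varrho^3e^{2t}$ points $u$ for each pair $(R,t)$. The pair $\tilde v,\tilde w$ shows that $\Lambda ua^t\in\mathcal S$.

The orbit stays high until time $t$. For $0\le s\le\log(1/\varrho)$ we have $|v|_s\ll\varrho^{3/2}$. For $\log(1/\varrho)\le s\le t/2$ we use $w'\cdot u_*=0$ to get $|w|_s\ll\max(\varrho e^{-s/2},\varrho\delta e^s)\ll\varrho^{3/2}$. For $t/2\le s\le t$ we have $|\tilde v|_s\ll\varrho^2$. If $c_0$ is small, it follows that $\Lambda uB_ta^s\subset X_{\ge M}$ for $0\le s\le t$.

The discs $uB_t$ have radius $e^{-3t/2}$ and lie in $B$. We check that they overlap boundedly.
\begin{itemize}
\item Two different vectors $\tilde v,\hat v$ give points $u_*$ at distance at least $\varrho/(\tilde v_3\hat v_3)$, since $\tilde v\wedge\hat v$ is a nonzero multiple of $w$. This is much larger than both values of $\delta$, so the discs are disjoint.
\item For the same $\tilde v$ and different $t$, the discs lie in disjoint annuli around $u_*$.
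\item For the same $\tilde v$ and $t$, different lines meet at an angle $\gg R/(\varrho^2e^t)$. So the centers are $\gg e^{-3t/2}$ apart.
\end{itemize}
Keeping a fixed proportion of the points for each $(R,t)$, we may thus assume that all discs are disjoint. There are $\gg L^2$ pairs $(R,t)$, so $\sum_{(u,t)}e^{-2t}\gg\varrho^3L^2=C_2^2$. For large $C_2$ this gives
\[
\sum_{(u,t)}e^{-ht}\ge1,\qquad\text{where }h=2+\frac1{2L}.
\]

Now iterate the construction $k$ times, starting from a fixed $\Lambda\in\mathcal S$. We obtain disjoint discs $uB_n$ with $kL\le n\le2kL$ and $\sum e^{-hn}\ge1$. So for some $n=n_k$ there are at least $e^{hn_k}/(2kL)$ of them. Their centers are $n_k$-separated, and the orbit segments stay in a fixed compact subset of $X_{\ge M}$. Lemma~\ref{lem:lower} gives a measure $\mu$ with $\mu(X_{\ge M})=1$ and $h_\mu(T)\ge2+1/(2L)$. Hence $\varphi(M)\gg1/M$, and Theorem~\ref{thm:SL3} is proved.

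\end{document}
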